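# Witt vector Schubert varieties are Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Schubert variety in a Witt vector affine flag variety is Cohen–Macaulay as a perfect scheme. This holds for all reductive groups, all parahoric levels and all primes, and proves Zhu's Cohen–Macaulayness conjecture after perfection. For $GL_2$ we prove the stronger conjecture of Cass and Lourenço that these varieties are $\varphi$-rational. We also construct explicit theta functions that embed the bounded pieces of the Witt vector affine Grassmannian in projective space.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$. Let $F$ be a complete discretely valued field of characteristic $0$ with residue field $k$ and uniformizer $\pi$, and let $G$ be a connected reductive group over $F$.

Kreidl [Kr] asked how much of the geometry of affine Grassmannians carries over to $F$, and in particular what the Schubert varieties should be. Zhu [Zh] and Bhatt–Scholze [BS] proved that for a parahoric subgroup $P$, the quotient $LG/P$ is an increasing union of perfections of projective schemes. Its *Schubert varieties* are the closures of Iwahori orbits. This paper is about their singularities.

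All schemes are perfect unless they are called *models*; a model of $X$ is a finite type $k$-scheme with perfection $X$. In particular, $\mathbb A^n$ and $\mathbb P^n$ denote perfections. Write $\varphi$ for Frobenius and put $H^i_x(X)=H^i_{\mathfrak m_x}(\mathcal O_{X,x})$.

Following [CL], $X$ is *Cohen–Macaulay* (CM) at $x$ if $H^i_x(X)=0$ for $i<\dim\mathcal O_{X,x}$. Equivalently, Frobenius is nilpotent on these local cohomology groups of any model. It is *$\varphi$-rational* if moreover the top groups are simple $\mathcal O_{X,x}[\varphi]$-modules. By [CL, Theorem 1.1], a connected $X$ of dimension $d$ is CM if and only if $\mathbb F_p[d]$ is perverse. It is $\varphi$-rational if and only if $\mathbb F_p[d]$ is perverse and simple.

### Previous results

In equal characteristic, seminormalized affine Schubert varieties are Cohen–Macaulay and globally $F$-regular [Fa, Ca, FHLR, CL]. The proofs use finite type Demazure resolutions with well-behaved anticanonical divisors. In mixed characteristic, the known models require uncontrolled Frobenius twists [CL, §1.3].

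Zhu conjectured that his canonical models are normal and Cohen–Macaulay [Zh, Conjecture III]. Cass and Lourenço conjectured that all Witt vector Schubert varieties are $\varphi$-rational [CL, §1.3]. Normality is known [AGLR, CX]. To my knowledge, the Cohen–Macaulay property was established only in the following cases.

- The variety $\mathrm{Gr}_{r,d}$ of all sublattices of colength $d$ in a fixed lattice of rank $r$. It has complete intersection equations ([HS], [Zh, Lemma B.4]).
- Small Schubert varieties, essentially those on which the loop group acts through its reduction modulo $p$. These include the varieties in minuscule admissible loci, and they are $\varphi$-rational [AGLR, CL]. For fixed $G$ and $F$ their dimension is bounded.

### New results

**Theorem A.** *For every $G$ and $P$, every Schubert variety in $LG/P$ is Cohen–Macaulay.*

**Corollary.** *Let $X\subset LG/P$ be a Schubert variety, or the $\mu$-admissible locus for an arbitrary cocharacter $\mu$. Put $d=\dim X$. Then $X$ is Cohen–Macaulay, the sheaf $\mathbb F_p[d]$ is perverse, and Kodaira vanishing holds: $H^i(X,\mathcal L^{-1})=0$ for $\mathcal L$ ample and $i<d$.*

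**Theorem B.** *Assume $\mathcal O_F=W_{\mathcal O_E}(k)$ for a finite extension $E/\mathbb Q_p$. Then all Schubert varieties for $GL_2$ are $\varphi$-rational. Thus their mod $p$ intersection complexes are the shifted constant sheaves.*

The assumption covers $\mathcal O_F=W(k)$ and the completed maximal unramified extension of every $p$-adic field.

Bhatt and Scholze proved that their determinant bundle $\mathcal L$ is ample using Keel's theorem. They remark that they are "not able to give a direct construction of enough sections" [BS, §1.2]. We give one.

**Theorem C.** *Let $\mathcal O_F=W(k)$. For $e_1,\dots,e_d\in W(k)^r$ there is a section $\theta_e\in H^0(\mathrm{Gr}_{r,d},\mathcal L)$, given locally by a resultant, such that*
$$\theta_e(\Lambda)=0\iff \textstyle\sum_i[x_i]e_i\in\Lambda\ \text{ for some }0\ne x\in k^d .$$
*Finitely many $\theta_e$ define a closed immersion into a projective space. On the whole affine Grassmannian of $SL_r$, there is a section of $\mathcal L$ vanishing exactly at the lattices that contain a nonzero finite sum $\sum_{j>0}[x_j]p^{-j}$ with $x_j\in k^r$.*

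I do not prove that Zhu's particular finite type models are Cohen–Macaulay, nor $\varphi$-rationality in higher rank.

### Method

The starting point for Theorem A is an idea of Brion [Br], recently used for $F$-rationality by Larson [La]. A bad singularity propagates to larger varieties under minimal parabolics, until one reaches the smooth flag variety. In the affine case this process need not end. We show that it can continue forever only for pairs of alcoves that differ by a translation. We exclude those pairs by running the process backwards to a wall.

For Theorem B we let the process run to infinity and compute the limit by arc descent.

## 2. Local algebra

Let $X$ be the perfection of an equidimensional finite type $k$-scheme of dimension $d$.

**Lemma 2.1.** *The non-CM locus of $X$ is closed. If $X$ is CM at all proper generizations of $x$, then $\mathfrak m_xH^i_x(X)=0$ for $i<\dim\mathcal O_{X,x}$.*

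*Proof.* Choose a model $X_0$. The coherent sheaves $K^j=\mathcal H^{-j}(\omega^\bullet_{X_0})$ carry Cartier operators $C$. The images of the powers of $C$ stabilize to a subsheaf $\underline K^j$ [Ga, Lemma 13.1].

We have $H^i_x(X)=\varinjlim_\varphi H^i_x(X_0)$. By local duality, the image of $H^i_x(X_0)$ in this limit is Matlis dual to $\underline K^j_x$, where $j=i+\dim\overline{\{x\}}$. So the non-CM locus is $\bigcup_{j<d}\operatorname{Supp}\underline K^j$.

Under the second hypothesis, this image has finite length. Hence for $a\in\mathfrak m_x$ and $h\in H^i_x(X)$ we get $\varphi^e(ah)=a^{p^e}\varphi^e(h)=0$ for large $e$. Since $\varphi$ is bijective, $ah=0$. ∎

Call $x$ *obstructed* if the top group $H^{\dim\mathcal O_{X,x}}_x(X)$ contains a nonzero element killed by $\mathfrak m_x$.

**Lemma 2.2.** *Let $y\in\mathbb A^1\times X$ lie over $x\in X$.*

(a) *If $X$ is CM at $x$, then $\mathbb A^1\times X$ is CM at $y$.*

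(b) *If $y$ is the generic point of the fibre, the converse holds, and $y$ is obstructed if and only if $x$ is.*

(c) *If $y$ is a $\kappa(x)$-rational point of the fibre, then $y$ is not obstructed.*

*Proof.* Put $M^i=H^i_x(X)\otimes_k k[t^{1/p^\infty}]$. By McCoy's theorem, an element of $\mathcal O_{X,x}[t^{1/p^\infty}]$ with a unit coefficient acts injectively on $M^i$.

If $y$ is generic in the fibre, then $H^i_y$ is the localization of $M^i$ at these elements, and $\mathfrak m_x$ generates $\mathfrak m_y$. This gives (a) for such $y$, and (b).

Otherwise $y$ is cut out in the fibre by a monic polynomial $f$, and $H^{i+1}_y$ is a localization of $M^i[1/f]/M^i$. This completes (a).

In (c) we may take $f=t$ after a translation. Then
$$H^{i+1}_y=\bigoplus_{a\in\mathbb Z[1/p],\ a>0}H^i_x(X)\,t^{-a}.$$
No nonzero element of this module is killed by every $t^{1/p^e}$. ∎

## 3. The effect of one simple reflection

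Let $I\subset P$ be an Iwahori subgroup, $\mathrm{Fl}=LG/I$, and $W_a$ the affine Weyl group. For $w\in W_a$, let $C_w\cong\mathbb A^{\ell(w)}$ be the corresponding $I$-orbit, $\eta_w$ its generic point, and $X_w=\bigsqcup_{v\le w}C_v$ its closure. See [AGLR, §3] for these basic facts.

It suffices to prove Theorem A for the $X_w$. Indeed, $\mathrm{Fl}\to LG/P$ is étale locally a product with a perfect flag variety, and the preimage of a Schubert variety is a Schubert variety. The CM property descends from the generic points of the fibres by faithful flatness. Translating by elements of length zero then reduces us to $w\in W_a$.

The *codimension* of a pair $(v,w)$ with $v<w$ is $\ell(w)-\ell(v)$. Call the pair *defective* if $X_w$ is not CM at $\eta_v$, and *obstructed* if $\eta_v$ is an obstructed point of $X_w$. Both terms include the condition $v<w$.

By Lemma 2.1, the non-CM locus of $X_w$ is closed and $I$-stable, so it is a union of cells. We must therefore show that there are no defective pairs. **Suppose there are, and let $c$ be the least codimension of a defective pair.**

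Fix a simple reflection $s$ and a side, left or right. Write $u'$ for $su$ or $us$ accordingly, and call $s$ an *ascent* of $u$ if $u'>u$. Let $P_s\supset I$ be the minimal parahoric attached to $s$. According to the side, put
$$Y=\{(gI,z)\in P_s/I\times\mathrm{Fl}: g^{-1}z\in X_w\}\qquad\text{or}\qquad Y=X_w\times_{LG/P_s}\mathrm{Fl}.$$
For $u\le w$, define $Y_u\subset Y$ by replacing $X_w$ with $C_u$. The second projection is a surjection $q:Y\to X'=X_{\max(w,w')}$. We use three facts.

**(Y1)** Zariski locally, $Y$ is isomorphic to $\mathbb A^1\times X_w$, with $Y_u$ corresponding to $\mathbb A^1\times C_u$. This holds because $I$-torsors are Zariski locally trivial.

**(Y2)** $Y$ is closed in a Zariski locally trivial $\mathbb P^1$-bundle over $X'$. It is the whole bundle if $w'<w$. Every fibre of $q$ is a point or $\mathbb P^1$.

It follows that $Rq_*\mathcal O_Y=\mathcal O_{X'}$. Indeed, $R^1q_*\mathcal O_Y$ is a quotient of the corresponding sheaf for the $\mathbb P^1$-bundle, which is zero. The finite part of the Stein factorization is a universal homeomorphism of perfect schemes, hence an isomorphism.

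**(Y3)** Suppose $v\le w$ and $v<v'$. Then $q^{-1}(\eta_{v'})$ meets $Y_v$ in one rational point, namely the generic point of $Y_v$. The rest of the fibre is empty if $v'\not\le w$. Otherwise it is an affine line in $Y_{v'}$ whose generic point is that of $Y_{v'}$. This is the usual multiplication rule for Bruhat cells.

**Proposition 3.1.** *Let $v<w$, and let $s$ be an ascent of $v$ on either side.*

1. *If $(v,w)$ is defective of codimension $c$, then $s$ is an ascent of $w$, and $(v',w')$ is defective.*
2. *If $s$ is an ascent of $w$ and $(v',w')$ is defective of codimension $c$, then $(v,w)$ is defective or $(v',w)$ is obstructed.*
3. *If $(v,w)$ is obstructed of codimension less than $c$, then $s$ is an ascent of $w$, and $(v',w')$ or $(v',w)$ is obstructed.*

*Proof.* Let $b\le c$ be the codimension of $(v,w)$. Put $x=\eta_{v'}\in X'$, and let $y$ be the generic point of $Y_v$. By (Y1) and Lemma 2.2(b), both properties of $(v,w)$ can be tested at $y\in Y$.

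Suppose $w'<w$. Then $Y$ is a $\mathbb P^1$-bundle over $X_w$, and $y$ is a rational point of the fibre over $x$. Also $X_w$ is CM at $x$, which has codimension $b-1<c$. By Lemma 2.2(a) and (c), $(v,w)$ is neither defective nor obstructed. This proves the assertions about ascents.

Now suppose $w'>w$; in particular $v'\ne w$. Localize $Y$ over $\mathcal O_{X',x}$ and put $A=q^{-1}(x)\setminus\{y\}$. Write $H^i_A$ for the cohomology of the structure sheaf with supports in $A$. Since $Rq_*\mathcal O=\mathcal O$, there is an exact sequence of $\mathcal O_{X',x}$-modules
$$\cdots\to H^{i-1}_x(X')\to H^{i-1}_A\to H^i_y(Y)\to H^i_x(X')\to H^i_A\to\cdots.\tag{3.1}$$

If $A$ is empty, all three assertions follow. So assume $v'<w$, and let $\zeta$ be the generic point of $A$.

The pair $(v',w)$ has codimension $b-1<c$, so $X_w$ is CM along $C_{v'}$. By Lemma 2.2(a), $Y$ is CM at every point of $A$. Its local rings have dimension $b$ at the closed points of $A$, and dimension $b-1$ at $\zeta$. The triangle
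$$\bigoplus_{a\in A\text{ closed}}R\Gamma_a\to R\Gamma_A\to R\Gamma_\zeta$$
therefore gives
$$H^i_A=0\quad(i<b-1),\qquad H^{b-1}_A\hookrightarrow H^{b-1}_\zeta(Y).\tag{3.2}$$

The fibre of $q$ is perfect, hence reduced, so $\mathfrak m_x$ generates $\mathfrak m_\zeta$. With Lemma 2.2(b), this shows:

(∗) If $H^{b-1}_A$ contains a nonzero element killed by $\mathfrak m_x$, then $(v',w)$ is obstructed.

For (1), the formulas (3.1) and (3.2) show that $H^i_y(Y)$ injects into $H^i_x(X')$ for $i<c$.

For (2), suppose $(v,w)$ is not defective. Then $H^i_x(X')$ injects into $H^i_A$ for $i<c$. Since $(v',w')$ is defective, (3.2) forces $0\ne H^{c-1}_x(X')\subset H^{c-1}_A$. This submodule is killed by $\mathfrak m_x$, by Lemma 2.1 and the minimality of $c$. Apply (∗).

For (3), we have $H^{b-1}_x(X')=0$ because $b<c$. Hence
$$0\to H^{b-1}_A\to H^b_y(Y)\to H^b_x(X')$$
is exact. Take $0\ne h\in H^b_y(Y)$ killed by $\mathfrak m_y$, and hence by $\mathfrak m_x$. If its image is nonzero, then $(v',w')$ is obstructed. Otherwise (∗) applies. ∎

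## 4. Proof of Theorem A

The group $W_a$ is the affine Weyl group of a reduced root system, with finite Weyl group $W_0$. The walls are the hyperplanes $\gamma=m$, where $\gamma$ is a root and $m\in\mathbb Z$. The base alcove $\mathfrak a$ is given by $0<\gamma<1$ for all $\gamma>0$.

Identify $w$ with the alcove $w\mathfrak a$. Then $\ell(w)$ counts the walls separating $w$ from $\mathfrak a$. The *direction* of a step $w\to ws$ is the root that is constant on the wall crossed and increases across it. Call an alcove *dominant* if all positive roots are $>0$ on it, and *strictly dominant* if they are all $>1$.

Counting separating walls gives the following facts.

**(A1)** A step in a positive direction from a dominant alcove increases length. It preserves dominance and strict dominance. A step in a negative direction from a strictly dominant alcove decreases length.

**(A2)** An alcove $w$ is dominant if and only if every simple reflection of $W_0$ is a left ascent of $w$. In that case $\ell(w)=\sum_{\gamma>0}\lfloor\gamma(w)\rfloor$.

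**(A3)** If $b$ is sufficiently deep in the Weyl chamber containing $a$, then $\ell(b)=\ell(a)+\ell(a^{-1}b)$.

**Lemma 4.1.** *Let $(v,w)$ be obstructed of codimension less than $c$, with $v$ dominant and $w$ strictly dominant. Then $wv^{-1}$ is a translation.*

*Proof.* Follow a generic ray from $v$ in a regular dominant direction. This gives a gallery $v_0=v$, $v_{j+1}=v_js_j$. Its directions $\gamma_j$ are positive, and every positive root occurs infinitely often among them.

By (A1) and Proposition 3.1(3), there are obstructed pairs $(v_j,w_j)$ of codimension less than $c$ with
$$w_0=w,\qquad w_js_j>w_j,\qquad w_{j+1}\in\{w_js_j,\ w_j\}.$$

Let $z_j\in W_0$ be the linear part of $w_jv_j^{-1}$. The step $w_j\to w_js_j$ has direction $z_j\gamma_j$. By induction and (A1), every $w_j$ is strictly dominant and every $z_j\gamma_j$ is positive.

Now $z_{j+1}$ equals $z_j$ or $z_js_{\gamma_j}$. In the second case $\ell(z_{j+1})>\ell(z_j)$, because $z_j\gamma_j>0$. So the sequence $z_j$ is eventually constant. Its final value sends every positive root to a positive root, and is therefore $1$. Since the lengths never decrease, $z_0=1$. ∎

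Let $(v,w)$ be defective of codimension $c$. By Proposition 3.1(1), so is $(uv,uw)$ whenever $\ell(uv)=\ell(u)+\ell(v)$. The same holds for multiplication on the right.

**Step 1. We may assume that $v$ is dominant, and then $w$ is dominant.**

Choose a translation $t^\nu$ very deep in the chamber containing $v^{-1}$. Let $b$ be the shortest element of $t^\nu W_0$. By (A3), $b^{-1}=uv$ with additive lengths, and $b^{-1}$ is dominant by (A2). So we may assume that $v$ is dominant. Then (A2) and Proposition 3.1(1) show that $w$ is dominant.

**Step 2. The element $g=wv^{-1}$ is a translation.**

By (A3), the pair $(b,gb)$ is defective of codimension $c$ for every sufficiently deep dominant alcove $b$. As in Step 1, $gb$ is then dominant. This forces the linear part of $g$ to be trivial, so $g=t^\beta$.

By (A2), we have $\sum_{\gamma>0}\gamma(\beta)=c>0$. Hence some simple root $\alpha$ satisfies $\alpha(\beta)\ge1$.

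**Step 3. Descent to a wall.**

Choose a dominant alcove $a$ that has a wall on $\alpha=0$ and is far from the other walls of the dominant chamber. Then $t^\beta a$ is strictly dominant. Crossing $\alpha=0$ increases the length of $a$, while the parallel step decreases the length of $t^\beta a$. By Proposition 3.1(1), the pair $(a,t^\beta a)$ is not defective.

Join $a$ to a very deep dominant alcove $b$ by a minimal gallery. All its directions are positive. So every alcove $u$ in it is dominant, $t^\beta u$ is strictly dominant, and $\ell(t^\beta u)-\ell(u)=c$.

Since $(b,t^\beta b)$ is defective, the gallery has a step $u\to us$ such that $(us,t^\beta us)$ is defective and $(u,t^\beta u)$ is not. Here $s$ is an ascent of both $u$ and $t^\beta u$, so $u<t^\beta u$ by the lifting property of the Bruhat order.

By Proposition 3.1(2), the pair $(us,t^\beta u)$ is obstructed, of codimension $c-1$. But the linear part of $t^\beta u(us)^{-1}$ is a reflection. This contradicts Lemma 4.1 and proves Theorem A. ∎

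*Proof of the Corollary.* Suppose $X_1,X_2$ are closed and CM of pure dimension $d$, and $X_1\cap X_2$ is CM of pure dimension $d-1$. The exact sequence
$$0\to\mathcal O_{X_1\cup X_2}\to\mathcal O_{X_1}\oplus\mathcal O_{X_2}\to\mathcal O_{X_1\cap X_2}\to0$$
shows that the union is CM. Intersections of perfect schemes are automatically reduced.

He, Schremmer and Yu proved Görtz's conjecture that admissible sets are shellable [HSY, Theorem A]. By [HSY, §1.2], every admissible locus is therefore built recursively from Schubert varieties by unions of the above kind. So $X$ is CM, and perversity follows from [CL, Theorem 1.1].

Choose a projective model $(X_0,\mathcal L_0)$ of $(X,\mathcal L)$. Then
$$H^i(X,\mathcal L^{-1})=\varinjlim_e H^i(X_0,\mathcal L_0^{-p^e}).$$
For large $e$, duality and Serre vanishing identify the dual of the $e$-th term with $H^0(X_0,K^i\otimes\mathcal L_0^{p^e})$. The transition maps are dual to those induced by the Cartier operator of $K^i$. That operator is nilpotent for $i<d$, by the proof of Lemma 2.1. ∎

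## 5. Proof of Theorem B

Write $\mathbb W(R)=W_{\mathcal O_E}(R)$. Teichmüller coordinates identify $\mathbb W$ with an infinite-dimensional affine space.

The *degree* of a scalar, vector, matrix or lattice over $\mathbb W$ at a geometric point is the largest $n$ such that it is divisible by $\pi^n$. For a scheme $S$ parametrizing such objects, put
$$H^j_n(S)=H^j_{\{\deg=n\}}\big(\{\deg\le n\},\mathbb F_p\big),$$
using étale cohomology with supports.

The variety $\mathrm{Gr}_N=\mathrm{Gr}_{2,N}$ has dimension $N$. Its $GL_2(\mathbb W)$-orbits are $O_n=\{\deg=n\}$ for $0\le 2n\le N$, and $O_n$ has codimension $2n$. The main task is to prove
$$H^{2n}_n(\mathrm{Gr}_N)=0\qquad(1\le n\le N/2).\tag{5.1}$$
Fix $n\ge1$. We first treat the limiting case $N=\infty$, where the equation $\det A=\pi^N$ becomes $\det A=0$.

### 5.1. Descent with supports

A *supported scheme* is a quasi-compact separated perfect $k$-scheme $S$, together with a closed subset $S_0$ whose complement is quasi-compact. Morphisms $f:T\to S$ must satisfy $f^{-1}(S_0)=T_0$. We give $S\times T$ the support $S_0\times T_0$. In §§5.1–5.2 we abbreviate $R\Gamma(S)=R\Gamma_{S_0}(S,\mathbb F_p)$.

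A *test point* is a map $\operatorname{Spec}V\to S$ sending the closed point into $S_0$. Here $V$ is a complete valuation ring of rank at most one with algebraically closed fraction field. We always allow $V$ to be enlarged.

If $T\to S$ is surjective on test points, then $T\sqcup(S\setminus S_0)\to S$ is an arc-cover. Étale cohomology with torsion coefficients satisfies arc descent [BM, Theorem 5.4]. The terms of the Čech nerve involving $S\setminus S_0$ have empty support. So $R\Gamma$ is a sheaf for the topology whose covers are the surjections on test points.

Call a set $\Sigma$ of test points of $S$ *definable* if it is the image of a morphism $T\to S$. It determines a subsheaf of $S$, so $R\Gamma(\Sigma)$ is defined. As in any topos, we have:

- Mayer–Vietoris for finite unions of definable sets;
- Čech descent for surjections of definable sets.

In particular, a morphism that induces a bijection of definable sets induces an isomorphism on cohomology. For $\Sigma'\subset\Sigma$, let $R\Gamma(\Sigma,\Sigma')$ be the fibre of the restriction map.

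We use three supported schemes:

- $U=\mathbb W^\times$, with full support;
- $D=\{\deg\le1\}\subset\mathbb W$, with support $\{\deg=1\}$ of codimension $1$;
- $Z_m=\{\deg\le m\}\subset\mathbb W^2$, with support $\{\deg=m\}$ of codimension $2m$.

If $S$ is a product of these whose support has codimension $\sigma>0$, then
$$H^j(S)=0\qquad(j\le\sigma).\tag{5.2}$$
Indeed, $S$ is open in an affine space, and $S_0$ is cut out by coordinates $t_1,\dots,t_\sigma$. So $H^j_{S_0}(S,\mathcal O)=0$ for $j<\sigma$, and
$$H^\sigma_{S_0}(S,\mathcal O)=\bigoplus_{a\in\mathbb Z[1/p]^\sigma_{>0}}\mathcal O(S_0)\,t^{-a}.$$
Frobenius fixes no nonzero element of this sum. The Artin–Schreier sequence now gives (5.2).

### 5.2. The cone $\det A=0$

For test points, degrees are measured at the closed point. We use the factorization theorem of Fargues and Fontaine [FF, §2.2 and Theorem 2.4.1]:

> In the domain $\mathbb W(V)$, elements of degree one are prime. An element of finite degree $m$ is a unit times a product of $m$ elements of degree one.

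Let $\partial Z_m$ be the set of vectors divisible by an element of degree one. It is the image of the multiplication map $D\times Z_{m-1}\to Z_m$, and it is empty for $m=0$.

**Lemma 5.1.** *Let $S$ be a product of copies of $U$ and of various $Z_i$, with support of codimension $\sigma$. If $2m+\sigma>0$, then*
$$H^j(Z_m\times S,\ \partial Z_m\times S)=0\qquad(j\le 2m+\sigma).$$

*Proof.* Let $\Sigma(r,l,m)\subset D^r\times D^l\times Z_m$ be the set of $(\xi,y,v)$ such that each $\xi_i$ divides $y_1\cdots y_l\,v$. By primality, this means that each $\xi_i$ divides $v$ or one of the $y_a$. So the set is definable.

We claim that, for all $S$ as in the statement and whenever $l+2m+\sigma>0$,
$$H^j(\Sigma(r,l,m)\times S)=0\qquad\text{for }j\le\delta:=l+2m+\sigma-r.$$
We use induction on $r$. The case $r=0$ is (5.2).

For $r>0$, cover the set by $E_a=\{\xi_1\mid y_a\}$ for $1\le a\le l$, and by $E_0=\{\xi_1\mid v\}$. The last set is empty if $m=0$. On $E_a$ write $y_a=u_a\xi_1$ with $u_a\in U$, and on $E_0$ write $v=\xi_1v'$. Treating $\xi_1$ as a new $y$-variable, we identify the intersections as follows.

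- An intersection of $b\ge1$ of the sets $E_1,\dots,E_l$ is $\Sigma(r-1,l-b+1,m)\times U^b\times S$. Its cohomology vanishes in degrees $\le\delta-b+2$. It enters the Mayer–Vietoris spectral sequence with shift $b-1$.
- The intersection of $E_0$ with $b\ge0$ of the other sets is $\Sigma(r-1,l-b+1,m-1)\times U^b\times S$. Its cohomology vanishes in degrees $\le\delta-b$. It enters with shift $b$.

The induction hypothesis applies because $l-b+1\ge1$. This proves the claim.

The $r$-fold fibre product of $D\times Z_{m-1}$ over $Z_m$ maps bijectively on test points onto $\Sigma(r,0,m)$. Čech descent therefore gives a spectral sequence
$$E_1^{r,j}=H^j(\Sigma(r,0,m)\times S)\ \Longrightarrow\ H^{r+j}(Z_m\times S,\ \partial Z_m\times S),\qquad r\ge0.$$
By the claim, its terms vanish for $r+j\le2m+\sigma$. ∎

**Proposition 5.2.** *Let $\mathcal A_\infty=\{A\in M_2(\mathbb W):\det A=0\}$. Then $H^j_n(\mathcal A_\infty)=0$ for $j\le2n$.*

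*Proof.* Let $B=\{\deg\le n\}\subset\mathcal A_\infty$, with support $\{\deg=n\}$.

A test point $A$ of $B$ has a column of finite degree. Dividing this column by its common prime factors gives a vector $v_0$ with no divisor of degree one. Some entry of $v_0$ has finite degree, and its prime factors do not divide the other entry. Hence every vector in $\mathbb W(V)^2$ proportional to $v_0$ is a $\mathbb W(V)$-multiple of $v_0$. Thus $A=v_0w_0^{\mathsf T}$, and in every factorization $A=vw^{\mathsf T}$ the vector $v$ is a multiple of $v_0$.

Map $Q_i=Z_i\times Z_{n-i}$ to $B$ by $(v,w)\mapsto vw^{\mathsf T}$. Let $B_i$ be the union of the images of $Q_0,\dots,Q_i$. Then $B_i=\{\deg v_0\le i\}$, so $B_{-1}=\emptyset$ and $B_n=B$.

The preimage of $B_{i-1}$ in $Q_i$ is $\partial Q_i=\partial Z_i\times Z_{n-i}$. Outside $\partial Q_i$, two test points with the same image differ by a unique unit, acting by $(v,w)\mapsto(uv,u^{-1}w)$.

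Consequently, the $r$-th term of the Čech nerve of $Q_i\to B$ is the union of $Q_i\times U^r$ and the preimage of $B_{i-1}$. These two sets meet in $\partial Q_i\times U^r$. Mayer–Vietoris and descent give
$$R\Gamma(B_i,B_{i-1})=\operatorname{Tot}_r R\Gamma(Q_i\times U^r,\ \partial Q_i\times U^r).$$
By Lemma 5.1, this complex has no cohomology in degrees $\le2n$. Induction on $i$ finishes the proof. ∎

### 5.3. Passing to the limit

Let $S$ carry a map from a rank two $\mathbb W$-bundle to $\mathbb W^2$ whose determinant is divisible by $\pi^N$. For example, $S$ can be $\mathrm{Gr}_M$ with $M\ge N$, or a scheme of matrices. Let $T\subset\mathrm{Gr}_N\times S$ be the closed subscheme on which the lattice $\Lambda$ contains the image of this map.

*The fibres of $T\to S$ are $\mathbb F_p$-acyclic.* At a geometric point, the cokernel of the map modulo $\pi^N$ is $\mathbb W/\pi^a\oplus\mathbb W/\pi^b$, with $a,b\le N\le a+b$. The fibre classifies its submodules of length $m=a+b-N$. As $m\le\min(a,b)$, these lie in the $\pi^m$-torsion $(\mathbb W/\pi^m)^2$. So the fibre is $\mathrm{Gr}_m$. This variety is paved by affine spaces, exactly one of which is a point, and $R\Gamma_c(\mathbb A^r,\mathbb F_p)=0$ for $r>0$.

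Give $T$ the degree function of $S$. Proper base change gives $H^j_n(T)=H^j_n(S)$. This degree function is at least $\deg\Lambda$. Pulling back and enlarging the support therefore defines a map
$$\tau_S:H^{2n}_n(\mathrm{Gr}_N)\to H^{2n}_n(T)=H^{2n}_n(S),$$
compatible with pullback in $S$.

**Lemma 5.3.** *For $M\ge N\ge 2n$, the map $\tau_{\mathrm{Gr}_M}$ is injective.*

*Proof.* These maps are transitive in $M$. To see this, pull back to the scheme of chains of three lattices, which is obtained from the last Grassmannian by two maps with acyclic fibres. So we may assume $M=N+1$. Then $T=\{\Lambda\supset\Lambda'\}$ is a $\mathbb P^1$-bundle over $\mathrm{Gr}_N$.

By Theorem A and the Artin–Schreier sequence, the local cohomology sheaves of $\mathbb F_p$ along $O_n$ vanish in degrees below $2n$. Hence the vanishing of a class in $H^{2n}_n(\mathrm{Gr}_N)$ can be checked Zariski locally.

Work in the open set $\{\deg\Lambda'\le n\}$ of $T$. The support $\{\deg\Lambda'=n\}$ is the union of a closed part $T_1$, where $\deg\Lambda=n$, and an open part $T_2$, where $\deg\Lambda=n-1$. Our map is the composite
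$$H^{2n}_n(\mathrm{Gr}_N)\to H^{2n}_{T_1}\to H^{2n}_{T_1\cup T_2}.$$

The first arrow is injective, because near each point of $O_n$ the bundle has a section with $\deg\Lambda'\le n$.

The kernel of the second arrow is a quotient of $H^{2n-1}_{T_2}$. Now $T_2$ is the section $\Lambda'=\Lambda\cap\pi^n\mathbb W^2$ over $O_{n-1}$. Locally it is $O_{n-1}\times\{0\}\subset\mathrm{Gr}_N\times\mathbb A^1$. By Theorem A, the local cohomology of $\mathcal O$ along $T_2$ starts in degree $2n-1$, where it equals
$$\bigoplus_{a>0}\mathcal H^{2n-2}_{O_{n-1}}(\mathcal O)\,t^{-a}.$$
This sheaf has no nonzero Frobenius-fixed sections. So $H^{2n-1}_{T_2}=0$. ∎

*Proof of (5.1).* The set $\{\pi^j:j\ge M\}\cup\{0\}$ is a profinite closed subscheme of $\mathbb W$. In Teichmüller coordinates it is defined by $a_j^2=a_j$, by $a_ia_j=0$ for $i\ne j$, and by $a_j=0$ for $j<M$. Let $\mathcal A_{\ge M}\subset M_2(\mathbb W)$ be its preimage under $\det$.

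Then $\mathcal A_\infty=\varprojlim_M\mathcal A_{\ge M}$. Étale cohomology commutes with this limit, so Proposition 5.2 gives
$$\varinjlim_M H^{2n}_n(\mathcal A_{\ge M})=0.$$

Let $h\in H^{2n}_n(\mathrm{Gr}_N)$. Then $\tau_{\mathcal A_{\ge M}}(h)=0$ for some $M\ge N$. Restrict this class to $\mathcal A_M=\{\det A=\pi^M\}$. We find that $\tau_{\mathrm{Gr}_M}(h)$ pulls back to zero under the map $\mathcal A_M\to\mathrm{Gr}_M$, $A\mapsto A\mathbb W^2$. This map has Zariski local sections, so $\tau_{\mathrm{Gr}_M}(h)=0$. By Lemma 5.3, $h=0$. ∎

*Proof of Theorem B.* By Theorem A, $\mathbb F_p[N]$ is perverse on $\mathrm{Gr}_N$. It has no quotient supported on the boundary, so it surjects onto the intersection complex. Let $K$ be the kernel.

Shifted smooth pullback is perverse exact and commutes with intermediate extension [Ca, §2]. Put $H=GL_2(\mathbb W/\pi^N)$. The projection and the action map $H\times\mathrm{Gr}_N\to\mathrm{Gr}_N$ differ by an automorphism. So both pull $K$ back, up to shift, to the analogous kernel on the product. Hence the cohomology sheaves of $K$ become constant on pullback along each orbit map $H\to O_n$. These maps have Zariski local sections, so the sheaves are constant on each $O_n$.

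Suppose $K\ne0$, and take the least $n$ with $K|_{O_n}\ne0$. Then $n\ge1$. On $\{\deg\le n\}$, the sheaf $K$ is a nonzero sum of copies of $\mathbb F_{p,O_n}[N-2n]$. Its inclusion in $\mathbb F_p[N]$ gives a nonzero element of $H^{2n}_n(\mathrm{Gr}_N)$, contradicting (5.1).

So $\mathbb F_p[N]$ is simple, and $\mathrm{Gr}_N$ is $\varphi$-rational. Every Schubert variety for $GL_2$ is isomorphic to some $\mathrm{Gr}_N$ or to a $\mathbb P^1$-bundle over one. The theorem follows by smooth pullback. ∎

## 6. Proof of Theorem C

### 6.1. Perfect resultants

The classical resultant of $d$ forms in $d$ variables vanishes exactly when they have a common nonzero zero. If $A$ and $B$ are systems of forms of degrees $a$ and $b$, then
$$\operatorname{Res}(A\circ B)=\operatorname{Res}(A)^{b^{d-1}}\operatorname{Res}(B)^{a^d}.\tag{6.1}$$
See [Jo, §5] for this and the other classical identities used below.

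Let $R$ be a perfect ring. Let $f=(f_1,\dots,f_d)$ be homogeneous of degree one in $R[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. For a large power $q$ of $p$, the system $f(x^q)$ consists of ordinary forms of degree $q$. Put
$$\operatorname{res}(f)=\operatorname{Res}\big(f(x^q)\big)^{1/q^{d-1}}\in R.$$
By (6.1), this is independent of $q$. It has three properties.

**(R1)** $\operatorname{res}(g\circ f)=\operatorname{res}(g)\operatorname{res}(f)$.

To see this, apply (6.1) to $A=g(x^q)$ and $B=f(x^{q^2})^{1/q}$. The system $B$ is obtained from $f(x^q)$ by taking $q$-th roots of the coefficients, so $\operatorname{Res}(B)=\operatorname{res}(f)^{q^{d-2}}$. Both factors in (6.1) thus have exponent $q^{2d-2}$, as required.

**(R2)** If $g_j=u_jx_j+h_j(x_1,\dots,x_{j-1})$ with $u_j\in R^\times$, then $\operatorname{res}(g)=\prod_j u_j$.

Indeed, replace each $h_j$ by $th_j$. The resultant vanishes nowhere, so it is a unit of $R[t^{1/p^\infty}]$. Since $R$ is reduced, it is constant in $t$. Evaluate at $t=0$.

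**(R3)** $\operatorname{res}(x_0,f(x_1,\dots,x_d))=\operatorname{res}(f)$.

This follows from the classical identity $\operatorname{Res}(x_0^q,A)=\operatorname{Res}(A)^q$.

### 6.2. The sections

Let $\rho:\widetilde X\to X=\mathrm{Gr}_{r,d}$ classify chains
$$W^r=\Lambda_0\supset\dots\supset\Lambda_d=\Lambda$$
whose quotients $Q_j=\Lambda_{j-1}/\Lambda_j$ are line bundles on the base. By [BS, §§6–8], we have $\rho_*\mathcal O=\mathcal O$ and $\rho^*\mathcal L=\bigotimes_jQ_j$.

On a small open subset $\operatorname{Spec}R\subset\widetilde X$, choose $b_j\in\Lambda_{j-1}$ lifting a generator $\bar b_j$ of $Q_j$. Over every perfect $R$-algebra, each element of $W^r/\Lambda$ is uniquely of the form $\sum_j[y_j]b_j$. In particular,
$$\sum_i[x_i]e_i\equiv\sum_j[f_j(x)]\,b_j\pmod\Lambda$$
for unique $f_j\in R[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. Since Teichmüller lifts are multiplicative, the $f_j$ are homogeneous of degree one. Define
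$$\theta_e=\operatorname{res}(f)\cdot\bar b_1\otimes\dots\otimes\bar b_d.$$

Suppose $b'_j$ is another choice, with $\bar b_j=u_j\bar b'_j$. The change of coordinates has the triangular form in (R2). So by (R1) and (R2), $\theta_e$ is independent of the choice. The local sections therefore glue on $\widetilde X$ and descend to $X$. The description of the zero locus is the defining property of the resultant.

Given $\Lambda\in X(k)$, choose a chain and take $e_j=b_j$. Then $f$ is the identity at this point, so $\theta_e(\Lambda)\ne0$.

If $\Lambda'\ne\Lambda$, choose $b\in\Lambda'\setminus\Lambda$. It lies in $\Lambda_{j-1}\setminus\Lambda_j$ for some $j$, and we may take $b_j=b$. Then $\theta_e(\Lambda)\ne0$ and $\theta_e(\Lambda')=0$.

The spaces $X$ and $X\times X$ are topologically noetherian. So finitely many $\theta_e$ generate $\mathcal L$ and separate points. The resulting map to projective space is perfectly proper and universally injective. It is a universal homeomorphism onto its image, hence a closed immersion of perfect schemes.

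Finally, consider the affine Grassmannian of $SL_r$. The lattices contained in $p^{-a}W^r$ form a copy of $\mathrm{Gr}_{r,ra}$. Take for $e$ the vectors $p^{-j}\epsilon_i$ with $a\ge j\ge1$, in order of decreasing $j$, where the $\epsilon_i$ are the standard basis vectors.

To compare $a$ with $a+1$, prefix the chain with the standard chain from $p^{-a-1}W^r$ to $p^{-a}W^r$. The system $f(x)$ becomes $(x',f(x))$, with $r$ new variables $x'$. By (R3) the sections are compatible as $a$ grows. They define a section on the whole affine Grassmannian with the stated zero locus. ∎

## References

[AGLR] J. Anschütz, I. Gleason, J. Lourenço, T. Richarz, *On the $p$-adic theory of local models*, arXiv:2201.01234.

[BM] B. Bhatt, A. Mathew, *The arc-topology*, Duke Math. J. 170 (2021).

[BS] B. Bhatt, P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).

[Br] M. Brion, *Multiplicity-free subvarieties of flag varieties*, Contemp. Math. 331 (2003).

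[Ca] R. Cass, *Perverse $\mathbb F_p$-sheaves on the affine Grassmannian*, arXiv:1910.03377.

[CL] R. Cass, J. Lourenço, *Mod $p$ sheaves on Witt flags*, arXiv:2503.01796.

[CX] R. Cass, Y. Xu, *Geometrization of the Satake transform for mod $p$ Hecke algebras*, arXiv:2211.16226.

[Fa] G. Faltings, *Algebraic loop groups and moduli spaces of bundles*, J. Eur. Math. Soc. 5 (2003).

[FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[FHLR] N. Fakhruddin, T. Haines, J. Lourenço, T. Richarz, *Singularities of local models*, arXiv:2208.12072.

[Ga] O. Gabber, *Notes on some $t$-structures*, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.

[HS] W. Haboush, A. Sano, *The normality of certain varieties of special lattices*, arXiv:1411.3814.

[HSY] X. He, F. Schremmer, Q. Yu, *Cohen–Macaulayness of local models via shellability of the admissible set*, arXiv:2603.05875.

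[Jo] J.-P. Jouanolou, *Le formalisme du résultant*, Adv. Math. 90 (1991).

[Kr] M. Kreidl, *On $p$-adic lattices and Grassmannians*, arXiv:1010.0349.

[La] M. Larson, *$F$-rationality of multiplicity-free subvarieties*, arXiv:2608.16999.

[Zh] X. Zhu, *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. of Math. 185 (2017).
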